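\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lord}{lord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ninv}{ninv}
\DeclareMathOperator{\NE}{\overline{NE}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
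\newcommand{\bM}{\mathbf{M}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bDelta}{\boldsymbol{\Delta}}
\newcommand{\bir}{\dashrightarrow}
\newcommand{\ve}{\varepsilon}

\title{On the minimal model program for foliations of corank one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E30, 37F75}
\keywords{Foliations, Minimal models, Termination, Generalized pairs.}

\begin{document}

\begin{abstract}
We prove that a foliation of corank one with canonical singularities on a smooth projective variety of any dimension has a minimal model or a Mori fibre space. As an application, its canonical divisor, when pseudo-effective, has a birational Zariski decomposition with rational coefficients.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The minimal model program (MMP) for a foliation $\cF$ looks for a birational model on which $K_\cF$ is either nef or negative along a fibration. One has to show that the steps of the program exist, and that they stop.

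On surfaces this is due to McQuillan and Brunella \cite{McQ08,Bru15}. For corank one foliations on threefolds it was done by Spicer, Cascini and Svaldi \cite{Spi20,CS21,SS22}. In higher dimension most of the theory concerns algebraically integrable foliations \cite{ACSS21,CHLX23,LMX25}. Without algebraic integrability, cone theorems in rank one were proved by Cascini and Spicer \cite{CS25} and by Li \cite{Li26}. The closest result to ours is that of Cascini and Spicer \cite{CS26}, who construct a terminating MMP for \emph{smooth} corank one foliations when $K_\cF$ is big or is not pseudo-effective.

Our main result allows arbitrary canonical singularities and makes no assumption on $K_\cF$.

\begin{theorem}\label{thm:main}
Let $X$ be a smooth projective variety, and let $\cF$ be a foliation of corank one on $X$ with canonical singularities. Then there is a finite sequence $\phi:X\bir X'$ of $K_\cF$-negative divisorial contractions and flips such that $X'$ is projective, $\Q$-factorial and klt, $\cF'=\phi_*\cF$ is canonical, and the following hold.
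\begin{enumerate}
\item If $K_\cF$ is pseudo-effective, then $K_{\cF'}$ is nef.
\item If $K_\cF$ is not pseudo-effective, then there is a contraction $X'\to Z$ with $\dim Z<\dim X'$ and $\rho(X'/Z)=1$ such that $-K_{\cF'}$ is ample over $Z$.
\end{enumerate}
More precisely, if $H$ is an ample $\R$-divisor whose class lies in no rational hyperplane of $N^1(X)_\R$, then the $K_\cF$-MMP with scaling of $H$ exists and terminates.
\end{theorem}

The proof uses two recent preprints on the classical MMP: OpenAI's proof of the existence of minimal models \cite{OAI26}, and Hashizume's termination theorem for klt pairs with big boundary \cite{Has26}. The statements we need are recalled in Section~\ref{ss:classical}. Some such input is unavoidable: for the projection $V\times\mathbb P^1\to\mathbb P^1$, Theorem~\ref{thm:main} gives a birational Zariski decomposition of $K_V$ whenever $K_V$ is pseudo-effective. See Remark~\ref{rmk:dep} for cases in which \cite{OAI26} is not needed.

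The proof has three parts. It uses neither reduction of singularities of foliations nor local first integrals.

First we construct the steps, by showing that each $K_\cF$-negative extremal ray is negative for some klt pair (Theorem~\ref{thm:cone}). If this failed, the semistability theorem of Guenancia and Taji \cite{GT22} would force a certain intersection number to grow faster than the volume function allows.

Next we show that the flips eventually avoid the codimension two singularities of $\cF$. As in \cite{Li26}, we replace an invariant subvariety by an invariant divisor $S$ over it, and apply adjunction there. Because of saddle-nodes, the resulting pair on $S$ need not be lc. We show that the excess is the irregularity of a closed $1$-form on $S$. This is a nef b-divisor, so $S$ carries an lc \emph{generalized} pair (Proposition~\ref{prop:adj}). Shokurov's method of special termination \cite{Fuj07} then applies.

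Finally, a Bott vanishing argument shows that the remaining flips are $K_X$-flips; Bott vanishing plays the same role in \cite{CS26}. These flips need not form a $K_X$-MMP with scaling, and $K_X$ need not be pseudo-effective. We show that they terminate by adapting the global argument of \cite[Section 3]{OAI26} (Proposition~\ref{prop:tail}).

\begin{corollary}\label{cor:main}
In Theorem~\ref{thm:main}, assume that $K_\cF$ is pseudo-effective. Then there is a resolution $p:W\to X$ such that the positive part $P_\sigma(p^*K_\cF)$ is a nef $\Q$-divisor. In particular, $\vol(K_\cF)$ is rational and the non-nef locus of $K_\cF$ is Zariski closed.
\end{corollary}

\section{Preliminaries}

We work over $\CC$ with the terminology of \cite{KM98,BCHM10}. Outside of local arguments, varieties are normal and projective. We put $n=\dim X$ and assume $n\geq2$, since the case $n=1$ is trivial. The coefficient of a prime divisor $E$ in $D$ is $\mu_ED$, and $A_X(E)$ is the log discrepancy. We write $\overline D$ for the b-divisor of pullbacks of an $\R$-Cartier divisor $D$.

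\subsection{Divisors}
Let $L$ be a big $\R$-divisor on a $\Q$-factorial variety $X$. For a prime divisor $E$ over $X$, put $\sigma_E(L)=\inf\{\ord_ED\mid 0\leq D\equiv L\}$. This is a continuous convex function on the big cone, and it does not increase when a nef class is added. The function $\vol^{1/n}$ is concave and $C^1$ on the big cone. The differential of $\vol$ at a nef and big class $Q$ is $nQ^{n-1}$ \cite{BFJ09}.

\begin{lemma}\label{lem:sigma}
Let $\pi:W\to X$ be a resolution. Let $\Xi$ be an $\R$-divisor on $W$ each of whose components $T$ is exceptional or has $\sigma_T(L)>0$. Assume that $\pi^*L+\Xi$ is big, and let $E$ be a prime divisor on $W$.
\begin{enumerate}
\item $\sigma_E(\pi^*L+\Xi)\geq\sigma_E(L)+\mu_E\Xi$.
\item $\vol(\pi^*L+\Xi)\leq\vol(L)$, with equality if $\Xi\geq0$.
\item If $\mu_E\Xi\leq-\beta<-\sigma_E(L)$, then $\vol(\pi^*L+\Xi)\leq\vol(\pi^*L-\beta E)<\vol(L)$.
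\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Xi=\Xi^+-\Xi^-$ and $S=\pi_*\Xi^+$. For small $c>0$, every effective divisor numerically equivalent to $L$ contains $cS$. So for each prime divisor $T$ on $X$, the function $x\mapsto\sigma_T(L+xS)$ has slope $\mu_TS$ on $[-c,0]$. By convexity, $\sigma_T(L+S)\geq\mu_TS$.

Let $0\leq D\equiv\pi^*L+\Xi$. The effective divisor $\pi_*(D+\Xi^-)\equiv L+S$ then contains $S$. Hence $D_X=\pi_*(D-\Xi)\equiv L$ is effective, and $D=\pi^*D_X+\Xi$ by the negativity lemma. This gives everything except the strict inequality in (3), which is \cite[Theorem A]{FKL16}.
\end{proof}

An \emph{$\ve$-approximation} of $L$ is a resolution $\pi:W\to X$ with a decomposition $\pi^*L=P+F$ such that:
\begin{itemize}
\item $P$ is ample and $P^n\geq\vol(L)-\ve$;
\item $F\geq0$, $\Supp F\cup\Exc\pi$ is snc, and $\Supp\pi_*F\subset\bB_+(L)$;
\item $\sigma_E(L)\leq\ord_EF\leq\sigma_E(L)+\ve A_X(E)$ for all $E$ over $X$.
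\end{itemize}
Let $\cD(L)$ be the set of effective $\Q$-divisors $D$ with $L-D$ ample. By continuity, $\sigma_E(L)=\inf_{D\in\cD(L)}\ord_ED$.

\begin{lemma}\label{lem:approx}
Let $X$ be $\Q$-factorial and klt, and let $\ve>0$.
\begin{enumerate}
\item Every nonempty set $\cD$ of effective $\Q$-divisors has a finite subset $\cD_0$ such that, for all $E$ over $X$,
\[
\min_{D\in\cD_0}\ord_ED\leq\inf_{D\in\cD}\ord_ED+\ve A_X(E).
\]
\item Every big $L$ has an $\ve$-approximation, and $W$ may be taken to dominate any given model.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a log resolution $X'\to X$. Since $X$ is klt, $A_{X'}\leq cA_X$ for some $c$. The multiplier ideals on $X'$ satisfy
\begin{equation}\label{eq:mult}
m\ord_ED-A_{X'}(E)\leq\ord_E\cJ(mD)\leq m\ord_ED,
\end{equation}
by their definition and by subadditivity \cite[9.5.20]{Laz04}. Take $m\geq c/\ve$. The ideal $\sum_{D\in\cD}\cJ(mD)$ is a finite sum, which gives (1).

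For (2), apply (1) to $\cD(L)$ and $\ve/2$. Enlarge $\cD_0$ by $\frac1m$ times a basis of $|mL'|$, where $L'$ is rational, $L-L'$ is small and ample, and $m$ is sufficiently divisible. On a high log resolution put $F=\min_{D\in\cD_0}\pi^*D$, so that the divisors $\pi^*D-F$ have no common point. Then $\pi^*L-F$ is the sum of a nef divisor and the pullback of an ample divisor. Its volume is close to $\vol(L)$ by Fujita approximation. Adding a small exceptional divisor to $F$ makes $\pi^*L-F$ ample.
\end{proof}

\subsection{Foliations}
All foliations have corank one. Thus $\cF$ is given by its conormal sheaf $\cO_X(-N_\cF)\subset\Omega_X^{[1]}$, which is saturated, integrable and of rank one, and $K_\cF=K_X+N_\cF$. If $\theta$ is a rational $n$-form and $\omega$ is a rational $1$-form defining $\cF$, we may take $K_\cF=\dv\theta-\dv\omega$ on all birational models at once. The induced foliation on a model $Y$ is $\cF_Y$.

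Put $\epsilon(E)=0$ if the prime divisor $E$ is invariant, and $\epsilon(E)=1$ otherwise. The non-invariant part of a divisor $\Gamma$ is $\Gamma^{\ninv}$. If $K_\cF$ is $\Q$-Cartier, let $a(E,\cF)$ be the discrepancy and put $A_\cF(E)=a(E,\cF)+\epsilon(E)$. The foliation is \emph{canonical} if $a(E,\cF)\geq0$ for all $E$, and \emph{lc} if $A_\cF(E)\geq0$ for all $E$.

Let $y$ be a local equation of $E$. The \emph{logarithmic order} $\lord_E\eta$ of a rational $1$-form $\eta$ is the largest $e$ such that $y^{-e}\eta$ has at most a logarithmic pole at the generic point of $E$. We have $\lord_E\omega=\ord_E\omega+1-\epsilon(E)$, so
\begin{equation}\label{eq:AF}
A_\cF(E)=(1+\ord_E\theta)-\lord_E\omega-\ord_EK_\cF.
\end{equation}
In particular, a quasi-\'etale cover multiplies $A_\cF$, like $A_X$, by the ramification index. So such covers preserve canonical singularities.

\begin{lemma}\label{lem:compare}
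If $X$ is $\Q$-factorial and klt, then $A_\cF\leq A_X$.
\end{lemma}

\begin{proof}
After a local quasi-\'etale cover, the conormal sheaf has a generator $\omega$. By \cite[Theorem 1.4]{GKKP11}, reflexive forms on a klt variety are regular on any resolution. Hence $a(E,\cF)=a(E,X)-\ord_E\omega\leq a(E,X)$.
\end{proof}

Let $X$ be klt and let $P\subset X$ be a subvariety of codimension two. \'Etale locally at a general point of $P$, there is a quasi-\'etale Galois cover $X'\to X$ with $X'$ smooth. We call $P$ a \emph{singular stratum} of $\cF$ if the induced foliation $\cF'$ is singular along the preimage $P'$ of $P$. There are finitely many singular strata.

\begin{lemma}\label{lem:strata}
Let $X$ be $\Q$-factorial and klt, let $\cF$ be canonical, and let $P$ be a singular stratum. Then the blowing-up of $P'$ induces an invariant divisor $E$ over $X$ with center $P$ and $a(E,\cF)=0$.
\end{lemma}

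\begin{proof}
We may assume $X=X'$. Let $\omega=a\,dx+b\,dy+\sum c_j\,dz_j$ generate the conormal sheaf, where $I=(x,y)$ is the ideal of $P$. All coefficients lie in $I$, so $0\leq a(E,\cF)=1-\ord_E\omega\leq0$.

We may assume that each $c_j\in I^2$. If $d\omega$ vanishes along $P$, this follows by differentiating. Otherwise, by Kupka's theorem \cite{Kup64}, there are coordinates in which $\omega$ involves only $x$ and $y$. In the chart $y=xs$, the coefficients of $ds$ and $dz_j$ in $\omega/x$ are then divisible by $x$. So $E$ is invariant.
\end{proof}

\subsection{Results from the classical MMP}\label{ss:classical}
For generalized pairs $(V,\Delta,\bM)$ we follow \cite{BZ16,HL22}. We write $\bDelta$ for the b-divisor of crepant boundaries. A divisor or b-divisor is \emph{NQC} if it is a nonnegative real combination of nef $\Q$-Cartier ones.

\begin{theorem}[\cite{OAI26,TX24,HL22}]\label{thm:MM}
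Let $(V,\Delta,\bM)$ be a $\Q$-factorial dlt generalized pair, projective over $U$, with $\bM$ NQC. If $K_V+\Delta+\bM_V$ is pseudo-effective over $U$, then some MMP for it over $U$ terminates with a minimal model.
\end{theorem}

Indeed, relative minimal models of smooth varieties exist by \cite[Section 3]{OAI26}. By \cite{TX24}, this implies that they exist for NQC lc generalized pairs. An MMP with scaling of an ample divisor then terminates by \cite{HL22}.

\begin{theorem}[{\cite[Theorem 1.1]{Has26}}]\label{thm:big}
If $(X,\Delta)$ is a projective klt pair and $\Delta$ is big, then every $(K_X+\Delta)$-MMP terminates.
\end{theorem}

A \emph{divisorial valuation} is a positive real multiple of some $\ord_E$. Log discrepancies and $\sigma$ extend to such valuations by homogeneity. The next statement is the ``local phase assertion'' of \cite{OAI26}.

\begin{theorem}[{\cite[Section 3]{OAI26}}]\label{thm:phase}
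Let $(V_i,o_i)$ be a sequence of algebraic Gorenstein klt germs of a fixed dimension $n\geq2$, with $o_i$ closed. Let a finite cyclic group $G_i$ act on $V_i$, fixing $o_i$, with a semi-invariant generator of the canonical sheaf. Choose $\gamma_i\in G_i$. After passing to a subsequence, there are a constant $c$, an integer $\ell>0$, and divisorial valuations $w_i$ centered at $o_i$ such that $A_{V_i}(w_i)\leq c$ and
\[
w_i(h)\equiv\ell\alpha\pmod{\Z}
\]
for every nonzero semi-invariant rational function $h$ with $\gamma_ih=e^{2\pi\sqrt{-1}\alpha}h$. In particular, $w_i$ is integer-valued on $\CC(V_i)^{G_i}$.
\end{theorem}

Let $D$ be an $\R$-Cartier divisor on a variety over $U$. A \emph{minimal decomposition} of $D$ is an equality $\overline D=\overline{D'}+\mathbf N$, where $D'$ is nef over $U$ on a birational model $V'$, and $\mathbf N\geq0$ is exceptional over $V'$. By the negativity lemma, $\mathbf N$ depends only on $D$.

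\begin{lemma}\label{lem:affine}
Let $(V,\Delta,\bM)$ be an lc generalized pair over $U$ with $\bM$ NQC, and let $H$ be an NQC divisor on $V$. Put $D(t)=K_V+\Delta+\bM_V+tH$, and assume that $D(\tau)$ is pseudo-effective over $U$ for some $\tau\geq0$. Then for $t$ in some interval $[\tau,\tau+\ve]$ with $\ve>0$, the divisor $D(t)$ has a minimal decomposition whose part $\mathbf N(t)$ is affine in $t$.
\end{lemma}

\begin{proof}
Pass to a $\Q$-factorial dlt modification, and run a terminating $D(\tau)$-MMP $V\bir V_1$. Its steps are $D(t)$-negative for $t$ close to $\tau$, so these generalized pairs are dlt on $V_1$. By \cite[Section 3]{HL22}, the transform of $D(\tau)$ is NQC over $U$, and for small $\ve>0$ every $D(\tau+\ve)$-MMP on $V_1$ is $D(\tau)$-trivial. Run one which terminates. On its output $V'$, the transform of $D(t)$ is nef over $U$ for all $t\in[\tau,\tau+\ve]$. So $V'$ gives all the required decompositions.
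\end{proof}

\section{Contractions and flips}

We begin with a slope inequality. The exact constant $\frac1{n-1}$ is essential in what follows.

\begin{lemma}\label{lem:slope}
Let $(Y,\Theta)$ be a $\Q$-factorial dlt pair of dimension $n$ with $Q=K_Y+\Theta$ nef. Let $\cF$ be a foliation on $Y$, and put $\Gamma=\lfloor\Theta\rfloor$ and $\mathcal N=K_Y+\Gamma-K_\cF-\Gamma^{\ninv}$. Then for every component $E$ of $\Gamma$,
\[
\mathcal N\cdot E\cdot Q^{n-2}\leq\frac1{n-1}\,E\cdot Q^{n-1}.
\]
\end{lemma}

\begin{proof}
By continuity we may add a small general ample divisor to $\Theta$ and perturb its fractional coefficients. So assume that $\Theta$ is rational and $Q$ is ample. Write $Q|_E=K_E+\Theta_E$.

At a general point of a prime divisor $P\subset E$, the pair $(Y,\Gamma)$ is a quasi-\'etale cyclic quotient of an snc pair $(Y',\Gamma')$. The pullback of $\mathcal N$ is the line subbundle of $\Omega^1_{Y'}(\log\Gamma')$ defining the foliation. Let $\omega$ generate it, and let $E'$ be the preimage of $E$.

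If $E$ is invariant, the residue of $\omega$ along $E'$ is a nonzero regular function. Hence $-\mathcal N|_E$ is $\Q$-effective, and the left side is at most $0$.

If $E$ is not invariant, then $\omega$ restricts to a nonzero $1$-form on $E'$ with at most logarithmic poles along $(\Gamma'-E')|_{E'}$. Now $\mu_P\Theta_E=1$ if $P\subset\Gamma-E$. Otherwise $\mu_P\Theta_E\geq1-\frac1m$, where $m$ is the ramification index of $E'\to E$. So, on an adapted cover, $\mathcal N|_E$ maps nontrivially to the orbifold cotangent sheaf of $(E,\Theta_E)$. This sheaf has rank $n-1$ and determinant $Q|_E$. Since $(E,\Theta_E)$ is lc and $Q|_E$ is ample, it is $Q|_E$-semistable by \cite[Theorem C]{GT22}. The inequality follows.
\end{proof}

\begin{proposition}\label{prop:klt}
Let $X$ be $\Q$-factorial and klt, and let $\cF$ be lc. Let $H$ be a nef $\R$-divisor and let $\mu\geq0$. Assume that
\[
C=H-K_\cF\qquad\text{and}\qquad B=K_X+\tfrac12C+\mu H
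\]
are ample. Then for every $c\in(0,1)$ there are $\lambda>0$ and a klt pair $(X,\Delta)$ with $\Delta\equiv c(\lambda H-B)$.
\end{proposition}

\begin{proof}
We first show that $H$ is big. By \cite{CP19}, if a log smooth lc pair $(W,\Theta_W)$ has $K_W+\Theta_W$ pseudo-effective, then $K_{\cF_W}+\Theta_W$ is pseudo-effective. Apply this on a log resolution of $(X,\Theta)$, where $\Theta$ is a general ample $\Q$-boundary with class close to $\frac12C+\mu H$. In the limit, $K_\cF+\frac12C+\mu H=(\mu+1)H-\frac12C$ is pseudo-effective. So $H$ is big.

Put $L_\lambda=\lambda H-B$. We only consider $\lambda$ so large that $L_\lambda$ is big and $\bB_+(L_\lambda)=\bB_+(H)$. If $S\subset\bB_+(H)$ is a prime divisor, then $H|_S$ is not big by \cite[Theorem 1.4]{Bir17}. So $L_\lambda|_S$ is not pseudo-effective, and
\begin{equation}\label{eq:null}
\sigma_S(L_\lambda)>0\quad\text{for all }\lambda.
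\end{equation}
The function $\lambda\mapsto\sigma_E(L_\lambda)$ is convex and decreases to a limit $s(E)$. By Lemma~\ref{lem:approx}(1) applied to $\bigcup_\lambda\cD(L_\lambda)$, the quotient $(\sigma_E(L_\lambda)-s(E))/A_X(E)$ tends to $0$ uniformly in $E$.

It suffices to prove that $s(E)\leq A_X(E)$ for all $E$. Indeed, some $L_\lambda$ then has an approximation $\pi^*L_\lambda=P+F$ with $c\ord_EF<A_X(E)$ for all $E$. We may take $\Delta=c\,\pi_*(P'+F)$ with $P'\sim_\R P$ general. So assume that $s(E_0)>A_X(E_0)$ for some $E_0$. From now on we omit pullbacks from the notation.

\medskip\noindent\emph{Step 1. Choices.}
Fix $\tau\in(0,1)$ with $\frac12C-2\tau B$ ample, and put $\delta=\tau/20$. Fix $\lambda\geq\mu+1$ and an approximation $L_\lambda=P_0+G$, on a model $W_0$ containing $E_0$, such that for all $E$
\begin{equation}\label{eq:G}
s(E)\leq\sigma_E(L_{2\lambda})\leq\sigma_E(L_\lambda)\leq\ord_EG\leq s(E)+\tfrac\delta2A_X(E).
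\end{equation}
Put $L=L_{2\lambda}$. These data stay fixed.

Let $k_1>2$ and $0<\ve\leq\delta/k_1$. Take an $\ve$-approximation $L=P+F$ on a model $\pi:W\to X$ dominating $W_0$, such that $\Gamma=\Exc\pi\cup\Supp F\cup\Supp G$ is snc. By \eqref{eq:null}, Lemma~\ref{lem:sigma} applies to every $L_{\lambda'}$ and every $\Xi$ supported on $\Gamma$. Put
\[
J=\sum_{E\subset\Gamma}A_X(E)E,\qquad J_\cF=\sum_{E\subset\Gamma}A_\cF(E)E.
\]
Since $\cF$ is lc, Lemma~\ref{lem:compare} and \eqref{eq:G} give
\begin{equation}\label{eq:FG}
0\leq J_\cF\leq J,\qquad-\delta J\leq F-G\leq\delta J.
\end{equation}
For $k\in[2,k_1]$, consider the big divisor
\[
Q_k=B+J+kP=K_W+\Gamma+(\tfrac12C+\mu H+kP)
\]
and the continuous function
\[
\Phi(k)=\frac1n\,\frac{d}{dy}\Big|_{y=0}\vol(Q_k+yG).
\]

\medskip\noindent\emph{Step 2. Minimal models of $Q_k$.}
The divisor $Q_k-K_W-\Gamma$ is ample. By \cite[Corollary 1.1.5]{BCHM10}, $[2,k_1]$ is a finite union of intervals, on each of which the $Q_k$ have a common $\Q$-factorial dlt minimal model $W\bir Y$. We claim that
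\begin{equation}\label{eq:contact}
J_Y\leq2G_Y,
\end{equation}
where the subscript denotes pushforward.

We have $Q_k=(k-1)L_{\lambda'}+J-kF$ with $\lambda'=2\lambda+\frac{2\lambda}{k-1}$. Convexity and \eqref{eq:G} give
\[
(k-1)\bigl(\sigma_E(L)-\sigma_E(L_{\lambda'})\bigr)\leq2\bigl(\sigma_E(L_\lambda)-\sigma_E(L)\bigr)\leq\delta A_X(E).
\]
Also $k\mu_EF\leq k\sigma_E(L)+\delta A_X(E)$. So for $E\subset\Gamma$, Lemma~\ref{lem:sigma}(1) yields
\[
\sigma_E(Q_k)\geq(1-2\delta)A_X(E)-\sigma_E(L)\geq\tfrac12A_X(E)-\mu_EG.
\]
If $E$ is not contracted on $Y$, then $\sigma_E(Q_k)=0$. This proves \eqref{eq:contact}.

Write $Q=(Q_k)_Y$. We have $\vol(Q_k+yG)\leq\vol(Q+yG_Y)$ for all $y$, with equality at $y=0$. Both sides are differentiable there, so $\Phi(k)=G_Y\cdot Q^{n-1}$.

\medskip\noindent\emph{Step 3. A differential inequality.}
For a divisor $D$ on $W$, put $\langle D\rangle=D_Y\cdot G_Y\cdot Q^{n-2}$. Set
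\[
p=\langle P\rangle,\qquad b=\langle B\rangle,\qquad h=\lambda\langle H\rangle,\qquad\rho=\langle B+J\rangle.
\]
Then $\Phi=\rho+kp$, and $\Phi'=(n-1)p$ in the interior of each interval.

If $D$ is nef on $W$, then $D_Y$ is a limit of movable classes. So $D_Y\cdot T\cdot Q^{n-2}\geq0$ for every effective divisor $T$ on $Y$, and in particular $\langle D\rangle\geq0$. Applying this to the nef divisors $\lambda H-G=P_0+B$ and $H$, we get
\begin{equation}\label{eq:barrier}
\langle\Xi\rangle\leq ah\qquad\text{whenever }0\leq\Xi_Y\leq aG_Y.
\end{equation}

On $W$ we have
\[
K_W+\Gamma-K_{\cF_W}-\Gamma^{\ninv}=B+J+\tfrac12C-(\mu+1)H-J_\cF.
\]
Sum Lemma~\ref{lem:slope} over the components of $G_Y$. By \eqref{eq:FG}--\eqref{eq:barrier} and the choice of $\tau$, we obtain the first of the inequalities
\begin{equation}\label{eq:two}
\rho+2\tau b\leq\frac\Phi{n-1}+3h,\qquad\rho\leq b+2h.
\end{equation}
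The second follows from \eqref{eq:contact} and \eqref{eq:barrier}.

To bound $h$, put $\Xi=(1+4\delta)F-G$. By \eqref{eq:FG} and \eqref{eq:contact}, $0\leq\Xi_Y\leq8\delta G_Y$. Since $F=2\lambda H-B-P$,
\[
\lambda H=L-L_\lambda=P-P_0+\Xi-4\delta(2\lambda H-B-P).
\]
Hence $h\leq p+8\delta h-8\delta h+4\delta(b+p)\leq2p+4\delta b$.

Add $\tau$ times the second inequality of \eqref{eq:two} to the first. As $5h\leq10p+\tau b$, we find
\[
(1+\tau)\rho\leq\frac\Phi{n-1}+10p.
\]
Substituting $\rho=\Phi-kp$ gives $(k+10)\Phi'\geq(n-2+\tau')\Phi$, where $\tau'=\tau/(1+\tau)$. Therefore
\begin{equation}\label{eq:growth}
\Phi(k_1)\geq\Phi(2)\,(k_1/12)^{n-2+\tau'}.
\end{equation}

\medskip\noindent\emph{Step 4. A lower bound for $\Phi(2)$.}
We have $Q_2=L_{4\lambda}+J-2F$, so $Q_2+2G\geq L_{4\lambda}$ by \eqref{eq:FG}. Put $\beta=2\sigma_{E_0}(L_{4\lambda})-A_X(E_0)$. By the assumption on $E_0$, we have $\beta>\sigma_{E_0}(L_{4\lambda})$. Lemma~\ref{lem:sigma}(3) gives
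\[
B^n\leq\vol(Q_2)\leq\vol(L_{4\lambda}-\beta E_0)<\vol(L_{4\lambda})\leq\vol(Q_2+2G).
\]
By the concavity of $\vol^{1/n}$, we get $\Phi(2)\geq c_1$ for some $c_1>0$ independent of $k_1$ and $\ve$.

\medskip\noindent\emph{Step 5. An upper bound for $\Phi(k_1)$.}
Let $w=\vol^{1/n}$, and let $d$ be its differential at $L$ on $N^1(W_0)_\R$. By Lemma~\ref{lem:sigma}(2), $d(G)=0$. Put $\gamma=B-G$. By \cite[Corollary 3.4]{BFJ09}, there is $c_2$ independent of the approximation such that, for $|x|\leq1$,
\[
\vol(L+x\gamma)\geq\vol(P+x\gamma)\geq P^n+nx\,P^{n-1}\cdot\gamma-c_2x^2.
\]
Let $\ve\to0$ and use both signs of $x$. We see that $nP^{n-1}\cdot\gamma$ tends to the derivative of $\vol$ at $L$ in the direction $\gamma$. Thus, for a fixed $c_3$ and all small $x>0$,
\[
\liminf_{\ve\to0}w(P+x\gamma)\geq w(L)+x\,d(B)-c_3x^2.
\]

Now take $x=1/k_1$ and put $v(y)=w(xQ_{k_1}+yG)$. Then $v(-x)\geq w(P+x\gamma)$. By Lemma~\ref{lem:sigma}(2) and concavity, $v(0)\leq w(L+xB)\leq w(L)+x\,d(B)$. Concavity also gives
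\[
x^{n-1}\Phi(k_1)=v(0)^{n-1}v'(0)\leq v(0)^{n-1}\,\frac{v(0)-v(-x)}x.
\]
Hence $\limsup_{\ve\to0}\Phi(k_1)\leq c_4k_1^{n-2}$ for large $k_1$, with $c_4$ independent of $k_1$. This contradicts \eqref{eq:growth} and Step 4.
\end{proof}

\begin{theorem}\label{thm:cone}
Let $X$ be $\Q$-factorial and klt, and let $\cF$ be lc. The $K_\cF$-negative extremal rays of $\NE(X)$ are discrete in the half-space $K_\cF<0$. Each such ray $R$ is spanned by a rational curve, and $(K_X+\Delta)\cdot R<0$ for some klt pair $(X,\Delta)$.
\end{theorem}

\begin{proof}
Assume first that $R$ is exposed. Choose a supporting function $H$ such that $C=H-K_\cF$ is ample. We claim that there is a klt pair with $(K_X+\Delta+\frac14C)\cdot R<0$. If $(K_X+\frac12C)\cdot R\leq0$, take $\Delta=0$. Otherwise $K_X+\frac12C+\mu H$ is ample for large $\mu$, and we apply Proposition~\ref{prop:klt} with $c$ close to $1$.

By the classical cone theorem, $R$ is spanned by a rational curve $\xi$ with $-(K_X+\Delta)\cdot\xi\leq2n$. Then $-K_\cF\cdot\xi=C\cdot\xi\leq8n$. So for any ample $C'$, only finitely many exposed rays are $(K_\cF+C')$-negative. Every extremal ray is a limit of exposed rays, so all $K_\cF$-negative extremal rays are exposed.
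\end{proof}

By \cite{BCHM10}, the contraction of $R$ exists, and so does its flip if the contraction is small. A divisorial contraction or flip leads to a $\Q$-factorial klt variety. As in \cite[Lemma 3.38]{KM98}, it does not decrease $a(E,\cF)$, and it increases $a(E,\cF)$ exactly when it is not an isomorphism at the generic point of the center of $E$. So canonical singularities are preserved. For canonical $\cF$, Lemma~\ref{lem:strata} then shows:
\begin{equation}\label{eq:nonew}
\parbox{0.8\textwidth}{each singular stratum after a step is the strict transform of a singular stratum which is not contained in the exceptional locus.}
\end{equation}

We now describe the MMP with scaling over a projective variety $U$. Call a class \emph{generic} if it lies in no rational hyperplane of $N^1(X)_\R$. Let $H$ be ample and generic. Write $K_i$ and $H_i$ for the transforms of $K_\cF$ and $H$ on the $i$th model $X_i$. Then $H_i$ is generic.

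Suppose that $K_i+tH_i$ is ample over $U$ for some $t>0$ and that $K_i$ is not nef over $U$. Let $t_i>0$ be the nef threshold. The face of $\NE(X_i/U)$ on which $K_i+t_iH_i$ vanishes is $K_i$-negative, so it is spanned by curves. If $\xi,\xi'$ are two of them, then $H_i$ vanishes on the rational class $\xi/(K_i\cdot\xi)-\xi'/(K_i\cdot\xi')$. So the face is a single ray $R_i$. If its contraction is birational, we pass to $X_{i+1}$, where $K_{i+1}+tH_{i+1}$ is ample over $U$ for $t$ slightly less than $t_i$. Thus the MMP with scaling of $H$ exists, and $t_0>t_1>\cdots$.

\section{Adjunction and Bott vanishing}

Let $S$ be an invariant prime divisor over $X$. Choose a rational $n$-form $\theta$ with a simple pole along $S$, and let $\theta_S$ be its residue. Choose a form $\omega$ defining $\cF$ which has a logarithmic pole with residue $1$ along $S$. We use $K_\cF=\dv\theta-\dv\omega$ on all models of $X$, and $K_S=\dv\theta_S$ on all models of $S$.

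If $\ord_Sx=1$, then $\omega-dx/x$ restricts to a rational $1$-form $\eta$ on $S$. It is closed because $\omega\wedge d\omega=0$. Other choices of $x$ and $\omega$ change $\eta$ by a form $d\log u$. So we obtain a well-defined b-divisor $\bM$ on $S$, the \emph{irregularity}, by setting
\[
\mu_P\bM=\max\{0,-\lord_P\eta\}.
\]
Its nefness is the rank one case of a theorem of Kedlaya \cite{Ked21}. We include the short proof.

\begin{proposition}\label{prop:adj}
We have $\bM=\overline M$ for a nef Cartier divisor $M$ on some model of $S$. Assume that $X$ is $\Q$-factorial and klt, $\cF$ is canonical, and $S$ is a divisor on $X$ with normalization $S^\nu$. Define $\Delta$ by
\[
K_\cF|_{S^\nu}=K_{S^\nu}+\Delta+\bM_{S^\nu}.
\]
Then $(S^\nu,\Delta,\bM)$ is an lc generalized pair, and the coefficients of $\Delta$ lie in $\{1-\frac1m\mid m\geq1\}\cup\{1\}$.
\end{proposition}

\begin{proof}
Take a smooth model of $S$ on which the poles of $\eta$ are snc. Analytically locally, $\eta=df+\sum\lambda_j\,dy_j/y_j$ with $f$ meromorphic and $\lambda_j\in\CC$. The function $f$ is unique up to adding a holomorphic function, and $\mu_P\bM=\max\{0,-\ord_Pf\}$ for every $P$. The fractional ideals $\cO+\cO f$ glue, and the resulting sheaf is algebraic by GAGA. On a higher model it becomes $\cO(M)$ with $M\geq0$, and then $\bM=\overline M$. The functions $f$ define a nowhere vanishing section of $\cO(M)/\cO=\cO(M)|_M$. Hence $M$ is nef.

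Let $P$ be a prime divisor over $S$. Choose a log resolution of $(X,S)$ on which $P$ is a divisor of the strict transform of $S$. Near a general point of $P$, take coordinates $x,y,z_j$ with $S=\{x=0\}$ and $P=S\cap T$, where $T=\{y=0\}$ contains the exceptional locus. The number $\mu_P\bDelta$ does not depend on the choice of $\theta$ and $\omega$. So we may take
\[
\theta=\frac{dx}x\wedge\frac{dy}y\wedge dz_1\wedge\cdots\wedge dz_{n-2},\qquad
\omega=y^{-k}\Bigl(a\frac{dx}x+b\frac{dy}y+\sum c_j\,dz_j\Bigr),
\]
where $a,b,c_j$ are regular without common factor and $a|_S=y^k$. The pullback of $K_\cF$ is locally $\kappa T$ for some $\kappa\in\Q$. Let $l\geq0$ be the least order along $P$ of $a|_S$, $b|_S$ and the $c_j|_S$. Then $\mu_P\bM=k-l$, so $1-\mu_P\bDelta=k-l-\kappa$.

Let $E$ be the monomial divisor with $\ord_Ey=1$ and $\ord_Ex>k$. Then $\lord_E\omega=l-k$, and \eqref{eq:AF} gives
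\begin{equation}\label{eq:adj}
1-\mu_P\bDelta=A_\cF(E)=A_\cF(T)-l.
\end{equation}
In particular $\mu_P\bDelta\leq1$.

Now let $P$ be a divisor on $S^\nu$. Pass to a smooth local quasi-\'etale cover $X'$ at a general point of its image. Let $P'\subset S'^\nu$ lie over $P$, with ramification index $m$. Each term of
\[
1-\mu_P\Delta=(1+\ord_P\theta_S)+\mu_P\bM-\ord_P(K_\cF|_{S^\nu})
\]
is multiplied by $m$ on the cover. So it suffices to show that this number is $0$ or $1$ when $X$ is smooth.

If $S$ is singular along the image of $P$, then that image is a singular stratum, and blowing it up is crepant for $\cF$ by Lemma~\ref{lem:strata}. After finitely many such blowings-up, $S$ is smooth at a general point of $P$. Apply \eqref{eq:adj} on this crepant model, with any smooth $T$ through $P$ transverse to $S$. We get $0\leq1-\mu_P\Delta=\epsilon(T)-l$, which is $0$ or $1$.
\end{proof}

\begin{proposition}\label{prop:bott}
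Let $f:X\to Z$ be a birational contraction which is not an isomorphism. Assume that $X$ is $\Q$-factorial, and that $-(K_X+\Delta)$ is $f$-nef for some klt pair $(X,\Delta)$. If $\Exc f$ meets no singular stratum of $\cF$, then $-N_\cF$ is not $f$-ample.
\end{proposition}

\begin{proof}
Assume the contrary, and put $\mathcal L=\cO_X(-N_\cF)$. Let $X^\circ$ be the preimage of an affine neighborhood of a point of $f(\Exc f)$, chosen so that $X^\circ$ meets no singular stratum. By Kawamata--Viehweg vanishing, $H^1(X^\circ,\mathcal L)=0$.

Let $X^1\subset X^\circ$ be the open set of points which have a smooth local quasi-\'etale cover on which the foliation is regular. Its complement has codimension at least three. Since $\mathcal L$ is Cohen--Macaulay \cite[Corollary 5.25]{KM98}, we have $H^1(X^1,\mathcal L)=0$.

On the smooth locus of an open subset of $X^1$, consider the connections $\nabla$ on $\mathcal L$ such that $\nabla\omega=\alpha\otimes\omega$ implies $d\omega=\alpha\wedge\omega$. These are the connections which extend Bott's partial connection. Two of them differ by a section of $\mathcal L\subset\Omega^{[1]}_X$. They exist on the local covers, and hence \'etale locally on $X^1$ by averaging. So they form an $\mathcal L$-torsor on $X^1$, and this torsor has a global section.

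We obtain a connection on the line bundle $\cO_{X^\circ}(-mN_\cF)$, for suitable $m>0$, whose local connection forms are reflexive $1$-forms. By \cite[Theorem 1.4]{GKKP11}, it induces a regular connection on the pullback of this bundle to a resolution of $X^\circ$. So the pullback has degree zero on every complete curve. This contradicts $f$-ampleness.
\end{proof}

\section{Termination}

In this section $X_0\bir X_1\bir\cdots$ is an infinite sequence of flips of a $K_\cF$-MMP with scaling over $U$, and $t_\infty=\lim t_i$. We freely \emph{truncate}, that is, discard finitely many steps and renumber. After truncating we may always assume that the scaling divisor $H$ is ample on $X_0$. To arrange this, replace $H$ by $K_0+tH_0$, with $t$ slightly larger than $t_0$, plus a pullback from $U$. This changes neither the steps nor whether $t_\infty=0$.

Put $\bE_i=\overline{K_i}-\overline{K_{i+1}}$. This b-divisor descends to the normalized graph of the flip. There it is effective, and its support is the preimage of the flipping locus. We have
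\begin{equation}\label{eq:scaling}
\overline{K_0+tH_0}=\overline{K_j+tH_j}+\sum_{i<j}\Bigl(1-\frac t{t_i}\Bigr)\bE_i,
\end{equation}
and $K_j+tH_j$ is nef over $U$ for $t\in[t_j,t_{j-1}]$.

\begin{definition}
An \emph{adjoint sequence} $V$ is a sequence of birationally identified lc generalized pairs $(V_i,\Delta_i,\bM)$, with morphisms $\iota_i:V_i\to X_i$, such that:
\begin{enumerate}
\item $\iota_i(V_i)$ is not contained in the flipping locus, and the $\iota_i$ commute with the flips;
\item $\bM=\overline M$ for a fixed nef Cartier divisor $M$, and the coefficients of all $\Delta_i$ lie in one DCC set;
\item $K_{V_i}+\Delta_i+\bM_{V_i}\sim_\Q\iota_i^*K_i$ and $\bDelta_i-\bDelta_{i+1}=\bE_i|_V$.
\end{enumerate}
\end{definition}

Here $\bE_i|_V$ is the pullback from the graph. It is zero if and only if $\iota_i(V_i)$ is disjoint from the flipping locus. A prime divisor $P$ over $V$ has $\mu_P(\bE_i|_V)>0$ if and only if its image in $X_i$ lies in the flipping locus.

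\begin{proposition}\label{prop:special}
For any adjoint sequence, $\iota_i(V_i)$ is disjoint from the flipping locus for all $i\gg0$.
\end{proposition}

\begin{proof}
We use induction on $\dim V$. The case of a point is trivial.

Let $\mathcal C_i$ be the finite set of images in $X_i$ of the lc centers of $(V_i,\Delta_i,\bM)$. By (3), $\mathcal C_{i+1}$ consists of the strict transforms of those members of $\mathcal C_i$ which are not contained in the flipping locus. So after truncating, all the pairs have the same lc places.

Let $V'$ be one of these places. For each $i$, extract $V'$ on a crepant model of $V_i$ with effective boundary and apply generalized adjunction. By \cite[4.5--4.9]{BZ16}, this makes $V'$ an adjoint sequence of smaller dimension. Apply the induction hypothesis to one place for each member of $\mathcal C_0$. After truncating, every flip is an isomorphism near the members of $\mathcal C_i$.

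Let $\mathcal P$ be the set of prime divisors $P$ over $V_0$ with $\mu_P\bDelta_0>0$ whose center meets the klt locus. This set is finite, by \cite[Proposition 2.36]{KM98} applied on a log resolution. For $P\in\mathcal P$, the sequence $\mu_P\bDelta_j$ is non-increasing. If $P$ is a divisor on infinitely many $V_j$, this sequence is eventually constant by the DCC. So after truncating, each $P\in\mathcal P$ either has constant coefficient or is a divisor on no $V_j$.

We claim that $\bE_i|_V$ is now exceptional over $V_j$ for all $i<j$. Otherwise some prime divisor $P$ on $V_j$ has $\mu_P\bDelta_i>\mu_P\bDelta_j\geq0$. Its image in $X_i$ lies in the flipping locus, so $P\in\mathcal P$. This contradicts the last truncation.

By the claim, for $t\in[t_j,t_{j-1}]$ the restriction of \eqref{eq:scaling} to $V$ is a minimal decomposition of $\iota_0^*(K_0+tH_0)$. So for $t>t_\infty$ its exceptional part is
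\[
\mathbf N(t)=\sum_i\max\Bigl\{0,1-\frac t{t_i}\Bigr\}\,\bE_i|_V.
\]
In particular, $\iota_0^*(K_0+t_\infty H_0)$ is pseudo-effective over $U$. Since $H_0$ is ample, $\iota_0^*H_0$ is NQC. By Lemma~\ref{lem:affine}, $\mathbf N(t)$ is affine on some interval $(t_\infty,t_\infty+\ve]$. Hence $\bE_i|_V=0$ whenever $t_i<t_\infty+\ve$.
\end{proof}

The next proof follows the termination argument of \cite[Section 3]{OAI26}, with the asymptotic base loci of $K_\cF$ in place of those of $K_X$. The stabilization in Step 1 goes back to Hacon \cite{Hac04}.

\begin{proposition}\label{prop:tail}
Assume that $U$ is a point and that $N_{\cF_i}\cdot R_i=0$ for all $i$. Then $t_\infty>0$.
\end{proposition}

\begin{proof}
Suppose $t_\infty=0$. Then $K_0$ is pseudo-effective. By hypothesis, $\bE_i=\overline{K_{X_i}}-\overline{K_{X_{i+1}}}$. For a divisorial valuation $u$, put
\[
e_j(u)=\sum_{i<j}u(\bE_i)=A_{X_j}(u)-A_{X_0}(u),\qquad e_\infty(u)=\sup_je_j(u).
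\]
By \eqref{eq:scaling}, $\sigma_u(K_0+tH_0)=\sum_i\max\{0,1-t/t_i\}\,u(\bE_i)$ for $t>0$. Hence
\begin{equation}\label{eq:squeeze}
\sigma_u(K_0+t_jH_0)\leq e_j(u),\qquad e_\infty(u)=\lim_{t\to0}\sigma_u(K_0+tH_0).
\end{equation}
Fix a log resolution $X'\to X_0$ and $c_0$ with $A_{X'}\leq c_0A_{X_0}$.

\medskip\noindent\emph{Step 1. There are $\ve_j\to0$ such that $e_\infty(u)-e_j(u)\leq\ve_jA_{X_0}(u)$ for all $u$.}

Fix an ample $\Q$-divisor $H'$ on $X_0$ and an integer $m>0$. For rational $t\in(0,1]$, consider the asymptotic multiplier ideal $\cJ_t=\cJ(m\|K_0+tH'\|)$ on $X'$. These ideals decrease as $t$ decreases. By Nadel vanishing and Castelnuovo--Mumford regularity, they are globally generated after twisting by one fixed line bundle. That bundle has a finite-dimensional space of sections, so $\cJ_t$ is constant for $t\leq t(m)$.

By \eqref{eq:mult}, for $t\leq t(m)$ we have
\[
m\sigma_u(K_0+tH')-A_{X'}(u)\leq u(\cJ_t)\leq m\sigma_u(K_0+t(m)H').
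\]
Let $t\to0$, and take $j$ with $t(m)H'-t_jH_0$ ample. Then \eqref{eq:squeeze} gives $e_\infty(u)-e_j(u)\leq c_0A_{X_0}(u)/m$.

\medskip\noindent\emph{Step 2. A countable set.}
Let $\mathcal E$ be the set of limits of convergent sequences $e_{j_a}(u_a)$, where $j_a\to\infty$, each $u_a$ is an integer-valued divisorial valuation, and $A_{X_0}(u_a)$ is bounded. We show that $\mathcal E$ is countable.

Choose a countable algebraically closed field $k\subset\CC$ over which $X'$ and all the flips are defined. For $f\in k(X')^*$, the integers $u_a(f)$ are bounded, because $|u(f)|\leq c_fA_{X_0}(u)$ for a constant $c_f$. So along a subsequence the $u_a$ converge pointwise to an integer-valued valuation $u$ of $k(X')$.

If $D$ is a $\Q$-Cartier divisor on a projective model over $k$, then $u_a(D)=u(D)$ for $a\gg0$. To see this, take an affine chart containing the center of $u$ on which a multiple of $D$ is principal. Then apply pointwise convergence to its equation and to generators of the coordinate ring.

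We claim that $u$ is trivial or divisorial. Otherwise we can blow up the center of $u$ indefinitely, starting from $X'$ and resolving away from the generic point of the center. Each center has codimension at least two, so after $m$ steps the relative canonical divisor over $X'$ has $u$-value at least $m$. Then $A_{X'}(u_a)\geq m$ for $a\gg0$, which is absurd for large $m$.

So there are countably many possibilities for $u$. By Step 1, $\lim_ae_{j_a}(u_a)=\sup_je_j(u)$. Thus $\mathcal E$ is countable.

\medskip\noindent\emph{Step 3. The Cartier indices of the $K_{X_j}$ are bounded.}

Otherwise, along a subsequence, there are closed points $x_j\in X_j$ whose local indices $r_j$ tend to infinity. The index one cover at $x_j$ is a Gorenstein klt germ. Its cyclic Galois group has order $r_j$ and acts faithfully on a generator $\theta_j$ of the canonical sheaf. Given $\alpha\in\R/\Z$, choose $\gamma_j$ acting on $\theta_j$ by $e^{2\pi\sqrt{-1}\alpha_j}$ with $\alpha_j\to\alpha$.

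Apply Theorem~\ref{thm:phase}, and let $u_j$ be the restriction of $w_j$ to $\CC(X_0)$. It is integer-valued and divisorial, and $A_{X_0}(u_j)\leq A_{X_j}(u_j)\leq c$. Write $u_j=m_j\ord_{E_j}$ with $m_j\in\Z$. If $\theta$ is a rational $n$-form on $X_0$, then
\[
A_{X_j}(u_j)=m_j(1+\ord_{E_j}\theta)+w_j(\theta_j/\theta)\equiv\ell\alpha_j\pmod{\Z}.
\]
Let $r$ be the Cartier index of $K_{X_0}$. Then $re_j(u_j)\equiv r\ell\alpha_j\pmod{\Z}$. The numbers $e_j(u_j)$ are bounded, so $r\ell\alpha$ lies in the image of $r\mathcal E$ in $\R/\Z$. Only countably many $\alpha$ have this property for some $\ell\geq1$. As $\alpha$ was arbitrary, this is a contradiction.

\medskip\noindent\emph{Step 4. Conclusion.}
Choose $r$ with $rK_{X_j}$ Cartier for all $j$, and choose a closed point $x_j$ in each flipping locus. Apply Theorem~\ref{thm:phase} to the index one covers with $\gamma_j=1$. For infinitely many $j$, we get an integer-valued divisorial valuation $u_j$ centered at $x_j$ with $A_{X_0}(u_j)\leq c$. Then $u_j(\bE_j)$ is a positive element of $\frac1r\Z$. But $u_j(\bE_j)\leq\ve_jc$ by Step 1, a contradiction.
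\end{proof}

\section{Proof of the main results}

Let $X$ be $\Q$-factorial and klt, and let $\cF$ be canonical. A \emph{frame} for $(X,\cF)$ is a birational morphism $\pi:Y\to X$ with a reduced invariant divisor $D$ on $Y$ such that:
\begin{itemize}
\item $Y$ is $\Q$-factorial and klt, and $K_{\cF_Y}=\pi^*K_\cF$;
\item $D$ contains $\Exc\pi$ and all singular strata of $\cF_Y$.
\end{itemize}
Then $\cF_Y$ is canonical, and $\pi(D)$ contains all singular strata of $\cF$.

\begin{lemma}\label{lem:frame}
If $X$ is smooth and $\cF$ is canonical, then $(X,\cF)$ has a frame.
\end{lemma}

\begin{proof}
Let $\mathfrak a$ be the ideal generated by the coefficients of local generators of the conormal sheaf. For every exceptional divisor $E$ over $X$,
\[
0\leq a(E,\cF)\leq a(E,X)-\ord_E\mathfrak a.
\]
Let $\Delta=\frac12(D_1+D_2)$, where $D_1,D_2$ are general members of a globally generated twist of $\mathfrak a$. Then $(X,\Delta)$ is klt. For each singular stratum $P$, the divisor $E_P$ obtained by blowing up $P$ has $a(E_P,X,\Delta)\leq0$. By \cite[Corollary 1.4.3]{BCHM10}, there is a $\Q$-factorial klt model $Y\to X$ which extracts exactly the $E_P$. By Lemma~\ref{lem:strata}, this model with $D=\sum E_P$ is a frame.
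\end{proof}

\begin{theorem}\label{thm:term}
Let $X$ be $\Q$-factorial and klt, let $\cF$ be canonical, and assume that $(X,\cF)$ has a frame. Let $X\to U$ be either a birational morphism or the morphism to a point. Then the $K_\cF$-MMP over $U$ with scaling of a generic ample $\R$-divisor terminates.
\end{theorem}

\begin{proof}
Suppose that the MMP is infinite. We first derive a contradiction under the following assumption.
\begin{itemize}
\item[$(*)$] Each $X_i$ has a frame $(\pi_i:Y_i\to X_i,D_i)$, the map $Y_i\bir Y_{i+1}$ is a birational contraction, and $D_{i+1}$ is the pushforward of $D_i$.
\end{itemize}
After truncating, all steps $X_i\bir X_{i+1}$ are flips and no component of $D_i$ is contracted. Let $S$ be a component of $D_0$. Then $a(S,\cF_i)=0$ for all $i$, so its center is never contained in a flipping locus. Apply Proposition~\ref{prop:adj} on each $Y_i$, with the same $\theta$ and $\omega$. It shows that the normalizations of the transforms of $S$ form an adjoint sequence.

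By Proposition~\ref{prop:special}, after truncating, the flipping loci are disjoint from $\pi_i(D_i)$. So they meet no singular stratum. By \eqref{eq:nonew}, neither do the flipped loci.

Let $X_i\to Z_i\leftarrow X_{i+1}$ be one of the flips. By Theorem~\ref{thm:cone}, there is a klt pair $(X_i,\Delta)$ with $K_{X_i}+\Delta\sim_{\R,Z_i}0$. Its transform on $X_{i+1}$ has the same properties. Applying Proposition~\ref{prop:bott} to both sides of the flip, we get $N_{\cF_i}\cdot R_i=0$. Thus
\[
K_{X_i}\cdot R_i=K_i\cdot R_i<0\quad\text{for all }i.
\]

If $X\to U$ is birational, let $\Delta$ be the pullback to $X_0$ of a small general ample divisor on $U$. If $U$ is a point, then $t_\infty>0$ by Proposition~\ref{prop:tail}, and we take a general $\Delta\sim_\R\ve H_0$ with $0<\ve<t_\infty$. In both cases $(X_0,\Delta)$ is klt, $\Delta$ is big, and every flip is $(K_X+\Delta)$-negative. This contradicts Theorem~\ref{thm:big}.

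If the given frame has $Y=X$, then $(*)$ holds with $Y_i=X_i$, by \eqref{eq:nonew}. So the theorem is proved in this case.

In general we construct the frames inductively. Given $(Y_i,D_i)$ and the step $X_i\to Z_i\leftarrow X_{i+1}$, run a $K_{\cF_{Y_i}}$-MMP over $Z_i$ with scaling of a generic ample divisor. By the case just proved, it ends with a model $Y_{i+1}$ on which the canonical divisor of the foliation is nef over $Z_i$. By the uniqueness of minimal decompositions, $\overline{K_{\cF_{Y_{i+1}}}}=\overline{K_{i+1}}$. Since $K_{i+1}$ is ample over $Z_i$, we get a crepant morphism $\pi_{i+1}:Y_{i+1}\to X_{i+1}$.

Let $D_{i+1}$ be the pushforward of $D_i$. It contains the singular strata of $\cF_{Y_{i+1}}$ by \eqref{eq:nonew}. The locus $\Exc\pi_{i+1}$ is divisorial because $X_{i+1}$ is $\Q$-factorial. A divisor contracted by $X_i\bir X_{i+1}$ has positive discrepancy over $X_{i+1}$, so it does not appear on $Y_{i+1}$. Hence $\Exc\pi_{i+1}\subset D_{i+1}$. So $(*)$ holds, and the proof is complete.
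\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:frame} and Theorem~\ref{thm:term}, the MMP with scaling of $H$ stops at a $\Q$-factorial klt model $X'$ with $\cF'$ canonical. Either $K_{\cF'}$ is nef, or the contraction of the last ray is of fibre type. The divisor $K_\cF$ is pseudo-effective if and only if $K_{\cF'}$ is, and this distinguishes the two cases.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $p:W\to X$ and $q:W\to X'$ be a common resolution. Then $p^*K_\cF=q^*K_{\cF'}+E$, where $K_{\cF'}$ is nef and $E\geq0$ is $q$-exceptional. So $P_\sigma(p^*K_\cF)=q^*K_{\cF'}$. The volume is $K_{\cF'}^n\in\Q$, and the non-nef locus is $p(\Supp E)$.
\end{proof}

\begin{remark}\label{rmk:dep}
Proposition~\ref{prop:tail} is needed only when $K_\cF$ is pseudo-effective and not big. If $K_\cF$ is not pseudo-effective, then $t_\infty>0$ automatically. If $K_\cF$ is big, we may take $\Delta\sim_\Q\ve K_0$ in the proof of Theorem~\ref{thm:term}. Moreover, Theorem~\ref{thm:MM} is used only in dimension at most $n-1$, and in dimension at most four it follows from \cite{TX24,HL22} and the classical MMP for smooth fourfolds. So for $n\leq5$, these two cases of Theorem~\ref{thm:main} do not depend on \cite{OAI26}.
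\end{remark}

\end{document}
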